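# Uniqueness and convexity of ground states in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dancer's uniqueness conjecture for the Lane–Emden equation on convex domains was recently proved in the plane, by two-dimensional methods. We prove three theorems valid in every dimension $N$.

1. The Lane–Emden ground state is unique, nondegenerate and power concave on every smooth convex domain, for an explicit range of exponents that does not depend on the domain.
2. The full analogue of Dancer's conjecture holds for the logarithmic nonlinearity.
3. In the sharp-interface problem, a drop of any volume in a strictly convex potential is unique and convex. This answers Almgren's question for isotropic surface tension and such potentials.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge2$, be a bounded convex domain, and let $p>1$ be subcritical. Dancer [Da] conjectured that
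$$-\Delta u=u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega \tag{LE}$$
has exactly one solution. A *ground state* is a solution attaining
$$S=\inf_{0\ne\phi\in H^1_0(\Omega)}\|\nabla\phi\|_2^2/\|\phi\|_{p+1}^2 .$$

For $N=2$, Lin [Li] proved that the ground state is unique and that $u^{-(p-1)/2}$ is convex; see also [BF]. Chen, Luo, Peng, Zhong and Zhou [CLPZZ] proved the conjecture for smooth planar domains. Bartolucci, Cosentino, Dutta and Thizy [BCDT] proved it for all convex planar domains. These proofs count nodal arcs or zeros of quadratic differentials.

For $N\ge3$, uniqueness is known on balls [GNN]. It is also known for $p$ close to $1$ [Li, DGP], and for $p$ close to the critical exponent under further hypotheses [Gr, LWZ]. In these results "close" depends on $\Omega$. Near $p=1$ the argument uses $\lambda_2(\Omega)/\lambda_1(\Omega)>1$, and this ratio tends to $1$ on elongated domains. Lee and Vázquez [LV] constructed *some* power concave solution. To my knowledge, there was no pair $N\ge3$, $p>1$ for which ground states were known to be unique, or even quasiconcave, on all smooth convex domains.

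**Theorem 1.** *Let $\Omega\subset\mathbb R^N$ be a smooth bounded convex domain.*

*(a) If $1<p\le1+\frac1{3N}$, then $u^{-(p-1)/2}$ is convex for every ground state $u$ of (LE).*

*(b) If $1<p\le1+\frac1{50N}$, then the ground state is unique. The Dirichlet eigenvalues of $-\Delta-pu^{p-1}$ satisfy $\lambda_1<0<\lambda_2$.*

The scale $1/N$ is that of the whole subcritical interval. The proof rests on the next theorem. Gallo, Mosconi and Squassina [GMS] constructed a log-concave solution of the equation below, and noted that uniqueness was unknown even for ground states.

**Theorem 2.** *Let $\Omega\subset\mathbb R^N$ be a smooth bounded convex domain, $\kappa>0$ and $\lambda\in\mathbb R$. The problem*
$$-\Delta\phi=\phi\,(\lambda+\kappa\log\phi^2),\quad\phi>0\ \text{ in }\Omega,\qquad \phi=0\ \text{ on }\partial\Omega\tag{LS}$$
*has exactly one solution. It satisfies $-D^2\log\phi\ge\kappa I$.*

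When the Dirichlet integral is replaced by the total variation, ground states become sets of least perimeter in $\Omega$ for their volume. With a potential $g$, the problem is
$$\min\Big\{F(E):=P(E)+\int_Eg\ :\ E\subset\Omega,\ |E|=\mathsf v\Big\}.\tag{A}$$

Almgren asked whether minimizers are convex when $\Omega=\mathbb R^N$ and $g$ is convex. This is known for small volumes [FM] and for large volumes [CC, LM]. Planar results are due to McCann [Mc2] and to De Philippis and Goldman [DG], who also proved connectedness in all dimensions. For $g=0$ and bounded convex $\Omega$, convex minimizers were known under a great-circle condition [SZ] and for large volumes [ACC].

**Theorem 3.** *Let $g:\mathbb R^N\to\mathbb R$ be convex. Assume that either $\Omega$ is bounded and convex, or $\Omega=\mathbb R^N$ and $g\to\infty$ at infinity. For every $0<\mathsf v<|\Omega|$, problem (A) has a convex minimizer. If $g$ is strictly convex, it is the only minimizer.*

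In particular, on every convex body the $L^1$ Sobolev quotient $\int|Du|/\|u\|_q$ is minimized by the indicator of a convex set, throughout the subcritical range $1\le q<\frac N{N-1}$.

**What is not proved.** Dancer's conjecture for (LE) remains open for $N\ge3$. Theorem 1 covers a small part of the subcritical range and does not exclude solutions of higher energy. Theorem 3 concerns the Euclidean perimeter. If $g$ is not strictly convex, it does not assert that every minimizer is convex.

**Method and credit.** For both (LS) and (A) we find a positive stress tensor and test it against a transport map. Transport is used as in Gromov's proof of the isoperimetric inequality and in [CE].

- As in [CLPZZ], we compare two functions at points with equal gradients.
- The uniqueness step in Theorem 2 is a Bakry–Émery computation.
- The subsolution in Section 4 is analogous to the two-point function of [DG].
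- The formula in Section 5 is related to Kolesnikov's identities for Fisher information [Ko].
- Section 7 uses circumscribed balls as in [ALM], and convex envelopes as in [ALL].

Section 7 is independent of Sections 2–6.

## 2. The logarithmic equation

In Sections 2–6, $\Omega$ is smooth, bounded and convex, $\nu$ is its outer normal, and $d=\operatorname{dist}(\cdot,\partial\Omega)$. For $\phi=e^{-V}$ we write
$$L_\phi=\Delta-2\nabla V\cdot\nabla=\phi^{-2}\operatorname{div}(\phi^2\nabla\,\cdot\,).$$
Nonzero nonnegative solutions of (LS) belong to $C^2(\overline\Omega)\cap C^\infty(\Omega)$. By Vázquez's maximum principle [Va], they are positive in $\Omega$ and satisfy $\partial_\nu\phi<0$.

**Lemma 2.1.** *Let $\phi$ solve (LS). A bounded, locally Lipschitz function $h$ with $L_\phi h\ge0$ weakly is constant.*

*Proof.* We may assume $h\ge0$. Let $\chi$ be a cutoff with $\chi=0$ on $\{d<\delta\}$, $\chi=1$ on $\{d>2\delta\}$, and $|\nabla\chi|\le1/\delta$. Testing with $\chi^2h$ gives
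$$\int\phi^2\chi^2|\nabla h|^2\le4\|h\|_\infty^2\int\phi^2|\nabla\chi|^2=O(\delta).\qquad\square$$

**Proof of Theorem 2.** By [GMS, Theorem 1.1] and scaling, (LS) has a solution $\phi=e^{-V}$ with $M:=D^2V>0$ in $\Omega$. It satisfies
$$\Delta V=|\nabla V|^2+\lambda-2\kappa V,\qquad L_\phi M=2M^2-2\kappa M.\tag{2.1}$$

Let $h=\min\{\kappa,\lambda_{\min}(M)\}$, which is locally semiconcave. At each point, $h$ is touched from above by $\kappa$ or by $V_{ee}$, where $e$ is a unit eigenvector for the least eigenvalue. Hence
$$L_\phi h\le2h(h-\kappa)\le0$$
almost everywhere, and also weakly by semiconcavity. By Lemma 2.1, $h$ is a positive constant. The same inequality then forces $h=\kappa$. Thus $M\ge\kappa I$.

Let $\phi_1$ be any solution, and put $f=\log(\phi/\phi_1)\in C^1(\overline\Omega)$. Subtracting the equations and differentiating gives $L_{\phi_1}\nabla f=2(M-\kappa I)\nabla f$. Therefore
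$$\tfrac12L_{\phi_1}|\nabla f|^2=|D^2f|^2+2\nabla f\cdot(M-\kappa I)\nabla f\ge0.$$
By Lemma 2.1, both terms on the right vanish. So $\nabla f$ is a constant vector $a$, and $a\cdot Ma\equiv\kappa|a|^2$.

If $a\ne0$, then $V$ is quadratic on lines parallel to $a$. This is impossible, since $V\to\infty$ at $\partial\Omega$. Hence $f$ is constant, and the equation gives $f=0$. $\square$

**Lemma 2.2.** *Let $w:\mathbb R^N\to\mathbb R$ be convex, with $\nabla w\in\overline\Omega$ almost everywhere. Put $B=D^2w(\nabla V)\,M$, where $D^2w$ is the Alexandrov Hessian. Then*
$$\int_\Omega\phi^2\operatorname{tr}\big[(M-\kappa I)(B-I)\big]\le0 .$$

*Proof.* The map $\nabla V:\Omega\to\mathbb R^N$ is a diffeomorphism. The tensor
$$\Sigma=\phi^2(M-\kappa I)=\nabla\phi\otimes\nabla\phi-\phi D^2\phi-\kappa\phi^2I$$
is divergence free by (2.1). It is continuous on $\overline\Omega$ and equals $|\nabla\phi|^2\nu\otimes\nu$ on $\partial\Omega$.

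Suppose first that $w$ is smooth, and put $T=\nabla w\circ\nabla V$. Integrate $\operatorname{div}(\Sigma(T-x))$ over $\{d>\delta\}$. Since $(y-x)\cdot\nu(x)\le0$ for $x\in\partial\Omega$ and $y\in\overline\Omega$, the boundary term has nonpositive upper limit as $\delta\to0$.

Moreover $\operatorname{tr}(\Sigma B)=\operatorname{tr}(M\Sigma\,D^2w)\ge0$. Fatou's lemma gives the claim for smooth $w$, and then for general $w$ by mollification. $\square$

## 3. A transport estimate for (LE)

In Sections 3–6 we assume $\varepsilon:=p-1\le\frac1{3N}$, and put
$$\theta=\frac{p-1}{p+1},\qquad\frac1\gamma=\frac1\theta-N-1=\frac2\varepsilon-N,\qquad\eta=\frac{e^{N\gamma^2/2}-1}\gamma,\qquad m_0=S^{1/\theta}.$$
Then $\eta<0.102$. If $\varepsilon\le\frac1{50N}$, then $\eta<0.0051$.

For a solution $u$ of (LE), write $m(A)=\int_Au^{p+1}$. Ground states are the solutions with $m(\Omega)=m_0$.

We use the following theorem of Fradelizi, Li and Madiman [FLM]. Let $\rho$ be a probability density on $\mathbb R^N$. Suppose that $\rho^{-s}$ is convex for some $0<s<1/N$, or that $\rho$ is log-concave and $s=0$. Then $t\mapsto\prod_{i=1}^N(t-is)\int\rho^t$ is log-concave for $t>Ns$. Taylor's formula for $\log\int\rho^t$ at $t=1$ therefore gives
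$$\log\int\rho^{1+a}\le a\int\rho\log\rho+\frac{Na^2}{2(1-Ns)^2}\qquad(a>0).\tag{3.1}$$

For $\phi\in H^1_0(\Omega)$ with $\|\phi_+\|_2=1$, define
$$\mathcal F(\phi)=\frac1\theta\log\int|\nabla\phi|^2-\int\phi_+^2\log\phi_+^2,\qquad\mathcal G(\phi)=\frac1\theta\log\frac{\|\nabla\phi\|_2^2}{\|\phi_+\|_{p+1}^2}.$$
Extend both to be invariant under positive multiples. We regard them as functionals on $\mathcal S=\{\|\nabla\phi\|_2=1,\ \phi_+\ne0\}$. They are of class $C^1$ and $C^2$ respectively. By Jensen's inequality,
$$\mathcal F\ge\mathcal G\ge\log m_0 .$$
On their sublevel sets, $\|\phi_+\|_{p+1}$ is bounded below, and by interpolation so is $\|\phi_+\|_2$. Both functionals therefore satisfy the Palais–Smale condition, by compact embedding.

The critical points of $\mathcal G$ are the multiples of solutions of (LE), and there $\mathcal G=\log m(\Omega)$. A critical point of $\mathcal F$, normalized by $\|\phi\|_2=1$, solves (LS) for some $\lambda$, with
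$$\kappa=\theta\int|\nabla\phi|^2 .$$
At least one such critical point exists, namely a minimizer.

Let $u=e^{-v}$ solve (LE). Let $C$ be the set of points at which $v$ has an affine minorant on $\Omega$ touching it, and put
$$\Gamma=\{y\in C:\ D^2v(y)\ge\tfrac12\theta\,u(y)^{\varepsilon}I\}.$$

**Proposition 3.1.** *For every solution $u$ of (LE) and every critical point $\phi$ of $\mathcal F$,*
$$m(\Gamma)+0.825\,m(C\setminus\Gamma)\ge(1-\eta)\,e^{\mathcal F(\phi)}\ge(1-\eta)\,m_0 .$$

*Proof.* Normalize $\|\phi\|_2=1$, and write $\mathbb E$ for integration against $\phi^2dx$. Let
$$w(z)=\max_{y\in\Omega}\big(z\cdot y-v(y)\big).$$
Every maximizer $y$ lies in $C$ and satisfies $\nabla v(y)=z$. At almost every $z$ the function $w$ is twice differentiable. There the maximizer is $\nabla w(z)$, and $D^2v(\nabla w(z))\,D^2w(z)=I$.

Put $T=\nabla w\circ\nabla V$, and let $B$ be as in Lemma 2.2. The matrix $M^{1/2}BM^{-1/2}$ is symmetric and positive definite. Let $t_1\le\dots\le t_N$ be the eigenvalues of $B^{-1}$, and put $\tau=\theta\,u(T)^\varepsilon/\kappa$. Then
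$$D^2v(T)=MB^{-1}\ge t_1M\ge(t_1/\tau)\,\theta\,u(T)^\varepsilon I.\tag{3.2}$$

We have $\Delta v=|\nabla v|^2+u^\varepsilon$ and $\nabla v(T)=\nabla V$. Also $\operatorname{tr}[(M-\kappa I)(B+B^{-1}-2I)]\ge0$. Hence
$$\begin{aligned}u(T)^\varepsilon-(\lambda+\kappa\log\phi^2)&=\operatorname{tr}[M(B^{-1}-I)]\\&\ge\kappa\Big(\sum t_i-N\Big)-\operatorname{tr}[(M-\kappa I)(B-I)].\end{aligned}$$
Now integrate, using Lemma 2.2 and $\mathbb E(\lambda+\kappa\log\phi^2)=\int|\nabla\phi|^2=\kappa/\theta$. This gives
$$\mathbb E\Big[\frac\tau\theta-\sum t_i\Big]\ge\frac1\theta-N=1+\frac1\gamma.\tag{3.3}$$

Define
$$Z=\phi^2e^{-\mathbb E\log\phi^2},\qquad J=e^{-\mathcal F(\phi)}\,u(T)^{p+1}\det B/\phi^2 .$$
Then $\tau=(J\,t_1\cdots t_N)^\theta(Z^\gamma)^{\theta/\gamma}$. This is a geometric mean, since $(N+1)\theta+\theta/\gamma=1$.

Let $\ell(x)=x-1-\log x\ge0$. For any geometric mean $\tau=\prod x_i^{\alpha_i}$ we have $\sum\alpha_ix_i-\tau=\tau\sum\alpha_i\ell(x_i/\tau)$. Also $\ell(x)+c\ge x(1-e^{-c})$, because $\ell(xe^{-c})\ge0$. Therefore
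$$J+\sum t_i+\frac{Z^\gamma}\gamma-\frac\tau\theta\ge\tau\big[\ell(J/\tau)+\ell(t_1/\tau)\big]\ge J\big(1-e^{-\ell(t_1/\tau)}\big).$$
By (3.1), $\mathbb EZ^\gamma\le1+\gamma\eta$. Together with (3.3), this gives
$$\mathbb E\big[Je^{-\ell(t_1/\tau)}\big]\ge1-\eta .$$

If $T(x)\notin\Gamma$, then $t_1/\tau<\frac12$ by (3.2), and so $e^{-\ell(t_1/\tau)}\le\frac12\sqrt e<0.825$. Finally, $T$ is injective, with the smooth left inverse $(\nabla V)^{-1}\circ\nabla v$. The area formula for this left inverse gives
$$\mathbb E[J\,1_A(T)]\le e^{-\mathcal F(\phi)}m(A\cap C)$$
for Borel sets $A$. The proposition follows. $\square$

## 4. Convexity

**Proposition 4.1.** *If $u$ solves (LE) and $G=u^{-\varepsilon/2}$ is not convex, then $m(\Omega\setminus C)\ge0.13\,m_0$.*

*Proof.* The function $G$ solves $G\Delta G-\theta^{-1}|\nabla G|^2=\varepsilon/2$. The linearization of this equation is
$$\mathcal N\psi=G\Delta\psi+\psi\Delta G-2\theta^{-1}\nabla G\cdot\nabla\psi ,$$
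and
$$(\Delta+pu^{p-1})(u^{1+\varepsilon/2}\psi)=u^p\,\mathcal N\psi .$$
Define
$$\psi(x)=\max_{y\in\Omega}\big[G(x)+\nabla G(x)\cdot(y-x)-G(y)\big].$$
This function is nonnegative, locally semiconvex and not identically zero. It vanishes on $C$, because $G=e^{\varepsilon v/2}$.

Fix $x$ and a maximizer $y$. Then $\nabla G(y)=\nabla G(x)$. With $s=G(y)/G(x)$, the equation gives $s\,\Delta G(y)=\Delta G(x)$. For $x'$ near $x$, put $y'=y+s(x'-x)$ and
$$\chi(x')=G(x')+\nabla G(x')\cdot(y'-x')-G(y').$$
Then $\chi$ touches $\psi$ from below at $x$. At that point,
$$\nabla\chi=D^2G\,(y-x),\qquad\Delta\chi=(y-x)\cdot\nabla\Delta G+(s-1)\Delta G ,$$
and so
$$\mathcal N\chi=(y-x)\cdot\nabla\big(G\Delta G-\theta^{-1}|\nabla G|^2\big)=0 .$$
Thus $\mathcal N\psi\ge0$ almost everywhere, and weakly by semiconvexity.

Consequently $\zeta=u^{1+\varepsilon/2}\psi$ satisfies $-\Delta\zeta\le pu^{p-1}\zeta$. Moreover
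$$0\le\zeta(x)\le u(x)+\tfrac\varepsilon2\max_{y\in\overline\Omega}\nabla u(x)\cdot(x-y).$$
The right side tends to $0$ at $\partial\Omega$, by convexity of $\Omega$. Test with $(\zeta-\delta)_+$ and let $\delta\to0$. We obtain $\zeta\in H^1_0(\Omega)$ and
$$S\|\zeta\|_{p+1}^2\le\int|\nabla\zeta|^2\le p\int u^{p-1}\zeta^2\le p\,m(\Omega\setminus C)^\theta\,\|\zeta\|_{p+1}^2 .$$
Hence $m(\Omega\setminus C)\ge p^{-1/\theta}m_0$. Since $\theta\le\frac1{13}$,
$$\frac1\theta\log p=\frac1\theta\log\frac{1+\theta}{1-\theta}\le\frac2{1-\theta^2}<2.02,$$
and $e^{-2.02}>0.13$. $\square$

**Proof of Theorem 1(a).** For a ground state, Proposition 3.1 gives $m(\Omega\setminus C)\le\eta\,m_0<0.13\,m_0$. Apply Proposition 4.1. $\square$

## 5. The second variation

Let $u=e^{-v}$ solve (LE). Write $L=L_u$ and $Q(\zeta)=\int(|\nabla\zeta|^2-pu^{p-1}\zeta^2)$.

On elongated domains, translations are almost in the kernel of $Q$. We therefore write variations as displacements $X$, and bound $Q$ below using only derivatives of $X$.

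**Lemma 5.1.** *Let $\zeta\in C^2(\overline\Omega)\cap C^\infty(\Omega)$ vanish on $\partial\Omega$, with $\int u\zeta=0$. Then $\zeta=uL\varphi$ for some $\varphi\in C^2(\overline\Omega)\cap C^\infty(\Omega)$ such that $uD^3\varphi$ is bounded and $X=\nabla\varphi$ is tangent to $\partial\Omega$. Put*
$$A=D^2\varphi,\qquad\mathcal D=\int u^2|\nabla A|^2,\qquad\mathcal H=\int u^2\operatorname{tr}(D^2v\,A^2).$$
*Then*
$$\int u^2|LX|^2=\mathcal D+2\mathcal H,\tag{5.1}$$
$$Q(\zeta)\ge\mathcal D+6\mathcal H-\theta\int u^{p+1}\big(2|A|^2+\varepsilon(\operatorname{tr}A)^2\big).\tag{5.2}$$

*Proof.* By Schauder theory, $u\in C^{3,\alpha}(\overline\Omega)$ for $\alpha<\varepsilon$. The Dirichlet kernel of $\Delta+u^\varepsilon$ is spanned by $u$. So we can solve $\Delta\chi+u^\varepsilon\chi=\zeta$ with $\chi=0$ on $\partial\Omega$. Put $\varphi=\chi/u$, so that $uL\varphi=\zeta$.

By Hopf's lemma, division by $u$ costs one derivative. Thus $\chi\in C^{2,\alpha}$ gives $u^\varepsilon\chi=u^p\varphi\in C^{1,\alpha}$. Then $\chi\in C^{3,\alpha}$ and $\varphi\in C^{2,\alpha}$ up to the boundary. Leibniz's rule shows that $uD^3\varphi$ is bounded. Also $2X\cdot\nabla u=\zeta-u\Delta\varphi=O(d)$. In particular,
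$$X\cdot\nabla v=O(1),\qquad|\nabla A|+|LX|+|D^2v\,X|=O(1/d).$$

We integrate by parts on $\{d>\delta\}$ and let $\delta\to0$. By these bounds, all boundary terms vanish in the limit except the one displayed below. The integrated Bochner formula with weight $u^2$, applied to each $X_i$, is (5.1).

Put $f=L\varphi$. Then
$$Q(\zeta)=\int u^2|\nabla f|^2-\varepsilon\int u^{p+1}f^2,\qquad\nabla f=LX-2D^2v\,X .$$
Two integrations by parts give
$$-4\int u^2\,LX\cdot D^2v\,X=4\mathcal H-2\int u^2(LD^2v)(X,X)+2\lim_{\delta\to0}\int_{\{d=\delta\}}u^2(\partial_\nu D^2v)(X,X).$$
We have $D^2v=\nabla u\otimes\nabla u/u^2-D^2u/u$ and $X\cdot\nabla u=O(d)$. So the last integrand converges to
$$u_\nu\,D^2u(X,X)=u_\nu^2\,\mathrm{II}(X,X)\ge0,$$
where $\mathrm{II}$ is the second fundamental form of $\partial\Omega$. Moreover $LD^2v=2(D^2v)^2+D^2(u^\varepsilon)$. Combining these facts with (5.1),
$$Q(\zeta)\ge\mathcal D+6\mathcal H-\int\big[2u^2D^2(u^\varepsilon)(X,X)+\varepsilon u^{p+1}f^2\big].$$

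Put $a=\operatorname{tr}A$ and $r=X\cdot\nabla v$. The last integral equals
$$\varepsilon\int u^{p+1}\big[2\varepsilon r^2-2D^2v(X,X)+(a-2r)^2\big].$$
The Bochner formula with weight $u^{p+1}$ reads
$$\int u^{p+1}\big(a-(p+1)r\big)^2=\int u^{p+1}\big[|A|^2+(p+1)D^2v(X,X)\big].$$
Use it to eliminate $D^2v(X,X)$. The terms in $ar$ and $r^2$ cancel, leaving $\theta\int u^{p+1}(2|A|^2+\varepsilon a^2)$. $\square$

**Proposition 5.2.** *Let $\varepsilon\le\frac1{50N}$, and let $u$ solve (LE) with $m(\Omega)\le1.006\,m_0$. Then $\lambda_1<0<\lambda_2$ for $-\Delta-pu^{p-1}$.*

*Proof.* Proposition 3.1 gives
$$m(\Omega\setminus C)\le0.0111\,m_0,\qquad m(\Omega\setminus\Gamma)\le\frac{0.0111}{0.175}\,m_0<0.0635\,m_0 .$$
By Proposition 4.1, $u^{-\varepsilon/2}$ is convex. That is, $D^2v+\frac\varepsilon2\nabla v\otimes\nabla v\ge0$.

Since $Q(u)<0$, we have $\lambda_1<0$. Let $\zeta$ minimize $Q$ under the constraints $\|\zeta\|_2=1$ and $\int u\zeta=0$. It suffices to prove $Q(\zeta)>0$. By elliptic regularity, Lemma 5.1 applies to $\zeta$.

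*A lower bound for $\mathcal H$.* We have $2A\nabla v=\Delta X-LX$ and $|\Delta X|^2\le N|\nabla A|^2$. So (5.1) gives
$$\int u^2|A\nabla v|^2\le N\mathcal D+\mathcal H .$$
Convexity and the definition of $\Gamma$ give
$$\mathcal H+\frac\varepsilon2\int u^2|A\nabla v|^2\ge\frac\theta2\int_\Gamma u^{p+1}|A|^2 .$$
Since $(1+\varepsilon/2)^{-1}=1-\theta$, it follows that
$$6\mathcal H\ge3\theta(1-\theta)\int_\Gamma u^{p+1}|A|^2-3N\varepsilon\mathcal D .$$
Insert this in (5.2), using $(\operatorname{tr}A)^2\le N|A|^2$, $N\varepsilon\le0.02$ and $\theta\le0.005$:
$$Q(\zeta)\ge0.94\,\mathcal D+\theta\int u^{p+1}|A|^2\,(2.985\cdot1_\Gamma-2.02).\tag{5.3}$$

*A lower bound for $\mathcal D$.* Let $k=-0.9$ on $\Gamma$ and $k=2.2$ elsewhere. Then
$$\int u^{p+1}(1+\theta k)^{1/\theta}\le\int u^{p+1}e^k\le(0.407\cdot1.006+9.03\cdot0.0635)\,m_0<m_0 .$$
The function $u|A|$ is Lipschitz and vanishes on $\partial\Omega$. Hölder's inequality and the definition of $S=m_0^\theta$ give
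$$\int u^{p+1}|A|^2(1+\theta k)\le S\,\big\|u|A|\big\|_{p+1}^2\le\int\big|\nabla(u|A|)\big|^2\le\mathcal D+\int u^{p+1}|A|^2 .$$
So $\mathcal D\ge\theta\int u^{p+1}|A|^2k$, and (5.3) yields
$$Q(\zeta)\ge0.04\,\theta\int u^{p+1}|A|^2 .$$

If $A\equiv0$, then $X$ is a constant vector tangent to $\partial\Omega$. Then $X=0$ and $\zeta=0$, which is false. Hence $Q(\zeta)>0$. $\square$

## 6. Proof of Theorem 1(b)

The spectral statement is contained in Proposition 5.2. Let $u_1,u_2$ be ground states, and put
$$U=\{\phi\in\mathcal S:\ \mathcal G(\phi)<\log(1.006\,m_0)\}.$$

*The two ground states are joined by a path in $U$.* By Theorem 1(a), we may apply (3.1) to $\rho=u_i^2/\|u_i\|_2^2$, with $s=\varepsilon/4$ and $a=\varepsilon/2$. This gives
$$\mathcal F(u_i)\le\mathcal G(u_i)+\frac{N\varepsilon/4}{(1-N\varepsilon/4)^2}<\log m_0+0.0051<\log(1.006\,m_0).$$
Proposition 3.1, applied to $u_1$, shows that every critical value of $\mathcal F$ is at most $\log\frac{m_0}{1-\eta}<\log(1.006\,m_0)$.

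Consider the minimax level of $\mathcal F$ over paths in $\mathcal S$ joining the normalized $u_1$ and $u_2$. By the mountain pass theorem, it is either $\max_i\mathcal F(u_i)$ or a critical value. Since $\mathcal G\le\mathcal F$, some such path lies in $U$.

*Every critical point of $\mathcal G$ in $U$ is a nondegenerate local minimum.* Let $u$ be the corresponding solution of (LE). The Hessian of $\mathcal G$ on $\mathcal S$ is a positive multiple of $Q$ restricted to $\{\int u^p\zeta=0\}$. This space is the $Q$-orthogonal complement of the negative direction $u$. By Proposition 5.2, $Q$ is coercive on it.

By the Palais–Smale condition, every trajectory of the negative gradient flow of $\mathcal G$ in $U$ converges to one of these minima. Their basins are open and disjoint, and they cover $U$. So a path in $U$ cannot join two different critical points. Therefore $u_1=u_2$. $\square$

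## 7. Almgren's problem

Write $\delta_g(x,y)=g(x)+g(y)-2g(\frac{x+y}2)$. A *coupling* of $K$ and $E$ is a measure with marginals $1_K\,dx$ and $1_E\,dy$. Mean curvature means the sum of the principal curvatures. The main step is that a convex equilibrium is a global minimizer.

**Proposition 7.1.** *Let $g$ be smooth and convex. Let $K$ be a smooth convex body with positive principal curvatures, whose mean curvature equals $\mu-g$ for a constant $\mu$. For every bounded set $E$ of finite perimeter with $|E|=|K|$, there is a coupling $\pi$ of $K$ and $E$ such that*
$$F(E)-F(K)\ge\int\delta_g\,d\pi.\tag{7.1}$$

*Proof.* **Step 1: extending the normal.** Let $\Phi\in C^{1,1}(K)$ be any convex function equal to $-|x|^2/2$ on $\partial K$. Put
$$\xi=\nabla\Phi,\qquad R^2=|\xi|^2+2x\cdot\xi-2\Phi,\qquad Y=\frac{x+\xi}R,\qquad\Pi=I-Y\otimes Y .$$
For $x\in K$ and $y\in\partial K$,
$$0\le\Phi(y)-\Phi(x)-\xi(x)\cdot(y-x)=\tfrac12\big(R(x)^2-|y+\xi(x)|^2\big).\tag{7.2}$$
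So $K$ lies in the closed ball with center $-\xi(x)$ and radius $R(x)$. It follows that $R\ge\frac12\operatorname{diam}K$, that $|Y|<1$ in the interior, and that $Y=\nu$ on $\partial K$. Since $\nabla R=D^2\Phi\,Y$,
$$DY=R^{-1}(I+\Pi\,D^2\Phi).\tag{7.3}$$

**Step 2: the key inequality.** Let $\Phi$ be the largest convex function with these boundary values. It belongs to $C^{1,1}(K)$ by the theorem of Caffarelli, Nirenberg and Spruck [CNS], which applies to smooth data on smooth uniformly convex domains. We claim that
$$R^{-1}\big(N-1+\operatorname{tr}(\Pi\,D^2\Phi)\big)\le\mu-g\quad\text{a.e. in }K.\tag{7.4}$$

Fix an interior point $x$ where $\Phi$ is twice differentiable. Since $\Phi$ is a convex envelope, $x=\sum\alpha_ix_i$ with $\alpha_i>0$ and $\sum\alpha_i=1$, where the $x_i\in\partial K$ are zeros of (7.2). The normals at these points are $\nu_i=(x_i+\xi)/R$. The Hessian of (7.2) along $\partial K$ at $x_i$ is the form
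$$q_i=R\,\mathrm{II}_{x_i}-I\ge0\quad\text{on }\nu_i^\perp .$$
Move each $x_i$ along $\partial K$ with a velocity $\tau_i$. By convexity of $\Phi$,
$$D^2\Phi(x)(\bar\tau,\bar\tau)\le\sum\alpha_i\,q_i(\tau_i,\tau_i),\qquad\bar\tau=\sum\alpha_i\tau_i.\tag{7.5}$$

Let $W$ be the orthogonal complement of the vectors $x_i-x$, and let $P_W$ be the orthogonal projection onto $W$. The function $\Phi$ is affine on the convex hull of the $x_i$, so $W^\perp\subset\ker D^2\Phi(x)$. Also $P_W\nu_i=P_WY$ for every $i$. Hence the operator
$$O=P_W\Pi P_W=P_W(I-\nu_i\otimes\nu_i)P_W$$
does not depend on $i$, and it is positive definite on $W$.

For an orthonormal basis $(e_j)$ of $W$, put
$$\tau_{ij}=(I-\nu_i\otimes\nu_i)\,O^{-1/2}e_j .$$
For fixed $i$, these vectors are orthonormal in $\nu_i^\perp$. Moreover $P_W\tau_{ij}=O^{1/2}e_j$ for every $i$. Summing (7.5) over $j$ gives
$$\operatorname{tr}(\Pi\,D^2\Phi)\le\sum\alpha_i\operatorname{tr}q_i=R\sum\alpha_i\big(\mu-g(x_i)\big)-(N-1).$$
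Since $g$ is convex, this proves (7.4).

**Step 3: a positive stress.** Fix a uniformly convex $C^{1,1}$ function vanishing on $\partial K$, and add $\epsilon$ times it to $\Phi$. We keep the notation of Step 1 for the new $\Phi$. Now $\xi$ is bi-Lipschitz, and (7.4) holds with $\mu+C\epsilon$ in place of $\mu$. Constants $C$ do not depend on $\epsilon$. Define
$$\Sigma=DY+(\mu+C\epsilon-g-\operatorname{div}Y)\,I .$$
By (7.3) and (7.4),
$$\Sigma=R^{-1}\Pi\,D^2\Phi+cI\qquad\text{with a function }c\ge0.\tag{7.6}$$

For every Lipschitz vector field $X$,
$$\int_K\big[\operatorname{div}Y\operatorname{div}X-\operatorname{tr}(DY\,DX)\big]=\int_{\partial K}(\mu-g)\,X\cdot\nu .$$
Indeed, the left side depends on $Y$ only through its boundary values. For a smooth extension of $\nu$ that has unit length near $\partial K$, the identity is the divergence theorem for $X\operatorname{div}Y-DY\,X$. Consequently
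$$\int_K\operatorname{tr}(\Sigma\,DX)=\int_K\nabla g\cdot X+C\epsilon\int_{\partial K}X\cdot\nu.\tag{7.7}$$

**Step 4: transport in the variable $\xi$.** The push-forward of $1_K\,dx$ under $\xi$ is absolutely continuous. Let $\nabla w$ be the Brenier map from this measure to $1_E\,dy$, and let $\nabla\tilde w$ be its inverse. We take $w,\tilde w$ convex and Lipschitz on $\mathbb R^N$. Put
$$T=\nabla w\circ\xi,\qquad B=D^2w(\xi)\,D^2\Phi .$$
By [Mc1], almost everywhere $\det B=1$ and $D^2\tilde w(T)=D^2w(\xi)^{-1}$.

By (7.6), $D^2\Phi\,\Sigma$ is symmetric and nonnegative. Apply (7.7) to $X=\nabla w_\delta\circ\xi-x$, where $w_\delta$ is a mollification of $w$. Fatou's lemma gives
$$\int_K\operatorname{tr}[\Sigma(B-I)]\le\int_K\nabla g\cdot(T-x)+C\epsilon.\tag{7.8}$$

Next define
$$\psi(z)=\max_{x\in K}\big(|x+z|^2-|x|^2-2\Phi(x)\big)^{1/2}=\big(|z|^2+2\Phi^*(z)\big)^{1/2},$$
where $\Phi^*$ is the Legendre transform. The function $|x|^2+2\Phi$ is convex and vanishes on $\partial K$, so it is nonpositive. Hence $\psi$ is convex and $1$-Lipschitz. It is locally $C^{1,1}$, and $\nabla\psi\circ\xi=Y$.

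For mollifications $\psi_{\delta'}$ and $\tilde w_\delta$, the field $\nabla\psi_{\delta'}\circ\nabla\tilde w_\delta$ has length at most $1$. Therefore
$$P(E)\ge\int_E\operatorname{tr}\big[D^2\psi_{\delta'}(\nabla\tilde w_\delta)\,D^2\tilde w_\delta\big].$$
The integrand is nonnegative. Let $\delta\to0$ and then $\delta'\to0$, using Fatou's lemma, and change variables by $T$. Since $P(K)=\int_K\operatorname{div}Y$, we obtain
$$P(E)-P(K)\ge\int_K\operatorname{tr}\big[DY\,(B^{-1}-I)\big].\tag{7.9}$$

By (7.3) and (7.6), the sum of the trace integrands in (7.8) and (7.9) is
$$R^{-1}\operatorname{tr}\big[\Pi\,D^2\Phi\,(B+B^{-1}-2I)\big]+R^{-1}(\operatorname{tr}B^{-1}-N)+c\,(\operatorname{tr}B-N).$$
The matrix $(D^2\Phi)^{1/2}B(D^2\Phi)^{-1/2}$ is symmetric and positive definite, with determinant $1$. So each of the three terms is nonnegative. Since $\int_Eg=\int_Kg(T)$,
$$F(E)-F(K)+C\epsilon\ge\int_K\big[g(T)-g(x)-\nabla g(x)\cdot(T-x)\big]\ge\int_K\delta_g(x,T(x))\,dx .$$
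Let $\epsilon\to0$ along a sequence for which the induced couplings converge weakly. This proves (7.1). $\square$

**Proof of Theorem 3.** *The smooth case.* Suppose that $\Omega=\mathbb R^N$ and that $g$ is smooth and uniformly convex. Put $g_t=(1-t)|x|^2+tg$.

We use the standard theory of almost minimizers of perimeter [Ma, FM]:

- Minimizers exist and are bounded.
- If $t_k\to t$, minimizers for $g_{t_k}$ stay in a fixed ball and are uniformly almost minimal. A subsequence converges to a minimizer for $g_t$.
- If the limit has smooth boundary, the boundaries converge smoothly.

Let $\mathcal T$ be the set of $t\in[0,1]$ for which some body of volume $\mathsf v$ satisfies the hypotheses of Proposition 7.1 with potential $g_t$. By (7.1), that body is the unique minimizer. The centered ball shows that $0\in\mathcal T$.

The set $\mathcal T$ is open. Indeed, minimizers for nearby parameters converge smoothly to the unique minimizer. So they have positive principal curvatures, and they satisfy the Euler–Lagrange equation.

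The set $\mathcal T$ is also closed. A limit of convex minimizers is a convex minimizer $K$. Its tangent cones are convex minimal cones, hence half-spaces, so $\partial K$ is smooth. Its mean curvature is $H=\mu-g_t$. Simons' identity for its second fundamental form $h\ge0$ reads
$$\Delta h_{ij}=-D^2g_t(e_i,e_j)+(\partial_\nu g_t)\,h_{ij}+H\,(h^2)_{ij}-|h|^2h_{ij}.$$
At a null direction $e$ of $h$, this would give $(\Delta h)(e,e)<0$, which contradicts $h\ge0$. So $h>0$.

Hence $\mathcal T=[0,1]$. The minimizer for $g$ is therefore convex and satisfies (7.1).

*The general case.* Let $E$ be any minimizer of (A); it is bounded. Let $\varrho_k$ be an even mollifier of radius $k^{-2}$, and put
$$g_k=\big(g+k\operatorname{dist}(\cdot,\Omega)\big)*\varrho_k+|x|^2/k .$$
Let $F_k$ be the corresponding energy on $\mathbb R^N$. Let $K_k$ be its convex minimizer of volume $\mathsf v$, given by the smooth case. Then $F_k(E)\to F(E)$, and
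$$F_k(E)-F_k(K_k)\ge\int\delta_{g*\varrho_k}\,d\pi_k$$
for some couplings $\pi_k$ of $K_k$ and $E$.

We have $g_k\ge g+k\operatorname{dist}(\cdot,\Omega)$. So the convex sets $K_k$ have bounded perimeter and fixed volume, and they stay in a fixed ball. A subsequence converges to a convex body $K\subset\overline\Omega$ of volume $\mathsf v$, with $F(K)\le\liminf F_k(K_k)$. Passing to the limit,
$$0\ge F(E)-F(K)\ge\int\delta_g\,d\pi\ge0$$
for a coupling $\pi$ of $K$ and $E$. Thus $K$ is a minimizer.

If $g$ is strictly convex, $\pi$ is concentrated on the diagonal. Then $E=K$ up to a null set. $\square$
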